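\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Claim}{Claim}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}

\title[Hyperbolicity for almost every parameter]{Hyperbolicity and shadowing for almost every parameter in generic $C^1$ families of three-dimensional flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in a generic $C^1$ family of three-dimensional vector fields, with any finite number of parameters, all chain transitive sets without singularities are hyperbolic for Lebesgue almost every parameter. Consequently almost every member of a generic $C^1$ family of nonsingular three-dimensional flows, or of surface diffeomorphisms, satisfies Axiom A and the no-cycle condition. We also deduce that, for almost every parameter, a nontrivial chain transitive set has the shadowing property if and only if it contains no singularity.
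\end{abstract}

\maketitle

\section{Introduction}

Hyperbolic sets have the shadowing property, and the geometric Lorenz attractor does not \cite{Kom}. X. Wen and L. Wen \cite{WW} identified the cause: in a nontrivial chain transitive set that is singular hyperbolic or multisingular hyperbolic, one singularity rules out intrinsic shadowing. Their theorems assume some hyperbolicity from the start. Behind them lies a broader question. For a typical flow, is a singularity the only thing that can destroy hyperbolicity and shadowing? In this article we show that in dimension three and in the $C^1$ topology it is, even when ``typical'' has the demanding sense of Kolmogorov: almost every parameter in a generic family.

Let $M$ be a closed three-dimensional Riemannian manifold and let $A=[0,1]^k$, $k\ge1$. A \emph{family} is a collection $(X_p)_{p\in A}$ of vector fields on $M$ that is $C^1$ in $(p,x)$. Families form a Baire space in the $C^1$ topology, and \emph{generic} refers to a residual subset of it.

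Recall that a \emph{$\delta$-pseudo orbit} of a flow $\varphi_t$ is a sequence $(x_i,t_i)$ with $t_i\ge1$ and $\dist(\varphi_{t_i}(x_i),x_{i+1})<\delta$. A compact invariant set $\Lambda$ is \emph{chain transitive} if any two of its points are joined by $\delta$-pseudo orbits in $\Lambda$ for all $\delta$. It is \emph{nontrivial} if it is not a single orbit. It has the \emph{shadowing property} if for each $\varepsilon$ there is $\delta$ such that each $\delta$-pseudo orbit in $\Lambda$ is followed within $\varepsilon$, up to an increasing change of time, by a true orbit. Our main result is the following.

\begin{ThmA}
For a generic family $(X_p)$ and Lebesgue almost every $p$, every chain transitive set of $X_p$ that contains no singularity is hyperbolic.
\end{ThmA}

Even the density of such vector fields is a form of an old problem. Smale's conjecture says that hyperbolicity is $C^1$ dense among surface diffeomorphisms. Pujals and Sambarino \cite{PS} showed that homoclinic tangencies are the only possible obstruction, and Arroyo and Rodriguez Hertz \cite{ARH} and Crovisier and Yang \cite{CY} extended this to three-dimensional flows. Moreira \cite{Mo} showed that the Cantor set intersections behind Newhouse's $C^2$ examples \cite{N} are not $C^1$ stable. Shinohara \cite{Sh} has recently announced a proposed proof of Smale's conjecture. The nonsingular three-dimensional version is posed in \cite{CY}.

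An open dense set of parameters can have small measure, as smooth families of circle maps show \cite{He}. So density does not answer the question of Pugh and Shub \cite{PuS} and Palis \cite{Pa}, whether almost every member of a generic family has finitely many attractors. Berger \cite{B1,B2} showed that the answer is negative for diffeomorphisms in dimension at least three and for non-invertible surface maps, also for $C^1$ families. For $C^1$ surface diffeomorphisms, Theorem A gives a positive answer in the strongest form.

\begin{ThmB}
In a generic $C^1$ family of nonsingular vector fields on $M$, or of diffeomorphisms of a closed surface, Axiom A and the no-cycle condition hold on an open set of parameters of full measure. In particular almost every member has finitely many attractors.
\end{ThmB}

We then return to shadowing. Abdenur and D\'iaz \cite{AD} conjectured that a $C^1$ generic diffeomorphism with the shadowing property is hyperbolic. The next theorem gives this conclusion for three-dimensional flows, for almost every parameter. It also gives a converse to the obstruction of \cite{WW}, with no hypothesis of hyperbolicity.

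\begin{ThmC}
For a generic family $(X_p)$ and almost every $p$, a nontrivial chain transitive set of $X_p$ has the shadowing property if and only if it contains no singularity. The chain recurrent set has the shadowing property if and only if $X_p$ satisfies Axiom A and the no-cycle condition.
\end{ThmC}

We do not prove that chain classes with singularities are singular hyperbolic, as conjectured in \cite{CY}.

For a single system, our plan is the one outlined in \cite{Sh}. One passes to a piecewise smooth model with ``creases'' and makes its derivative hyperbolic. One then inserts sinks and sources, moves the invariant set off the creases, and smooths. The sine and cosine shears of Lemma \ref{distortion} also appear there. No result of \cite{Sh} is used. Enlarging gaps by $C^1$ perturbations goes back to \cite{Mo}, the sink construction is a variant of \cite{N}, and Lemma \ref{escape} adapts the growth lemma of billiard theory \cite{CM}. The new difficulty is that a $C^1$ small perturbation of a family cannot stop it from moving with $p$. We keep sinks alive by letting two near-tangencies cancel each other's drift (Claim \ref{slow}); the aim is similar to that of Berger's paratangencies. We do not prevent collisions with the creases, but make them all occur at the same few parameters (Proposition \ref{clean}).

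Sections 2, 3 and 4 contain the proofs of Theorems A, B and C.

\section{The Proof of Theorem A}

Fix a compact set $D\subset M$ and a cube $Q\subset A$. Call $p$ \emph{good} for a family if the union of the chain transitive sets of $X_p$ contained in $D$ is hyperbolic. This union is compact and upper semicontinuous in the vector field. So goodness is open in the family and the parameter together. Theorem A will follow from the next statement.

\begin{Proposition}\label{main}
Suppose that a family has no zero in $Q\times D$. For all small $\eta,\beta>0$ there is a family within $C^1$ distance $C\eta$ of it whose good parameters fill all but a fraction $C\beta$ of $Q$. The constant $C$ is independent of $\eta$ and $\beta$.
\end{Proposition}

Besides standard hyperbolic and ergodic theory, we use two results.

\smallskip
(I) \cite{ARH} \emph{Let $\Lambda$ be a compact invariant set of nonwandering, nonsingular points of a $C^2$ vector field on $M$. Suppose that the linear Poincar\'e flow on $\Lambda$ is dominated and that all periodic orbits in $\Lambda$ are hyperbolic saddles. Then $\Lambda$ is the union of a hyperbolic set and finitely many normally hyperbolic tori with irrational flow.}

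\smallskip
(II) \cite{KV} \emph{Let $f$ be a circle homeomorphism that is $C^3$ with derivative bounded away from zero, except for a jump of the derivative at one point. Then $f+\tau$ has rational rotation number for almost every $\tau$.}

\subsection{Conventions}

We make a bounded number of perturbations, Lipschitz in $(p,x)$, and mollify at the end. For a Lipschitz family, goodness also requires the field to be $C^1$ near the chain transitive sets in $D$. Fine mollification then preserves any compact set of good parameters. Constants in bounds written $C\eta$ or $C\beta$ depend only on the initial family, $Q$ and $D$. Other constants may depend on earlier choices.

\emph{Steps.} Suppose that almost every $p_0$ is the centre of arbitrarily small cubes $J$ over which our next aim can be reached, outside a fraction $C\beta$ of $J$. Suppose that the perturbation has Lipschitz norm at most $C\eta$, and uniform norm at most $\eta\beta$ times the side of $J$. It can then be cut off in a collar of relative width $\beta$. By Vitali's theorem, finitely many disjoint such cubes fill all but a fraction $\beta$ of the remaining parameters. We discard the rest and continue in these cubes. We call this a \emph{step}.

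\emph{Domains.} Over each cube we keep a compact \emph{domain} $Y$, initially $D$. We write $K^+$, $K^-$ and $K$ for the sets of points whose forward, backward and full orbits stay in $Y$. To \emph{excise} an attracting or repelling set is to remove an open trapping neighbourhood of it from $Y$. We do this only when the chain transitive sets inside are already hyperbolic. A chain transitive set that meets the neighbourhood lies in the excised set. Later perturbations are either arbitrarily $C^1$ small, or uniformly small and supported away from the excised sets. So it suffices to make $K$ hyperbolic. Open conditions on $K$ persist when $Y$ is slightly enlarged, and we use this freely.

\emph{Models.} Take finitely many discs transverse to the flow, with disjoint flow boxes. Let $\Delta_0\subset\Int\Delta_1$ be compact subsets of their interiors such that orbits near $D$ meet $\Int\Delta_0$ in bounded time. A \emph{kick} is a piecewise smooth homeomorphism $h$ of the discs, supported in $\Delta_0$ and Lipschitz close to the identity. Piecewise smooth means the following. There is a finite union $S$ of smooth arcs, the \emph{creases}, with finitely many endpoints and crossings, the \emph{vertices}. On each component of the complement, $h$ agrees with one of finitely many smooth maps, the \emph{branches}. All of these may depend smoothly on $p$.

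The \emph{model} is the flow whose orbits jump by $h$ at each disc. It is realised by a Lipschitz vector field: in each flow box add the generator of the isotopy $\mathrm{id}+\rho(t)(h-\mathrm{id})$, where $\rho$ increases smoothly from $0$ to $1$. This field is smooth off the orbit segments through $S$. Certain discs, the \emph{junction discs}, will be small and nearly orthogonal to the flow, with boxes of length one. There a uniformly small kick of Lipschitz norm $\eta$, jointly with $p$, costs $C\eta$. The other discs are added afterwards and carry only kicks that can be made arbitrarily small.

We read an orbit through its intersections with $\Delta_1$. A small set is followed along the intersections of one of its points, so the maps involved have no discontinuities. Time means flow time. A \emph{hit} is a passage through $S$, and an orbit without hits is \emph{regular}. A \emph{word} is an orbit segment with a choice of adjacent branch at each hit. Its derivative is a product of $2\times2$ matrices.

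The model is \emph{hyperbolic} if its bi-infinite words in $Y$ are uniformly hyperbolic of saddle type, and the creases at each hit are transverse to both $E^s$ and $E^u$. These words form a compact space. Hence the same estimates hold, with a uniform rate $\lambda>0$, for long finite words of nearby models. Here \emph{nearby} allows a small change of $p$ and composition with $C^1$ small smooth kicks.

\subsection{A hyperbolic model}

By the theorems of Sard and Fubini we may take the family smooth, with all periodic orbits hyperbolic for almost every $p$. Let $\psi_t$ be the linear Poincar\'e flow. Along an orbit, let $d(s,t)$ be the logarithm of the ratio of the singular values of $\psi$ between times $s$ and $t$. This is a pseudometric on $\mathbb R$, and $d(s,t)\le C|s-t|$.

Given a finite union $\Sigma$ of closed transverse discs, a \emph{block} is an orbit segment with ends in $\Sigma$ and no other point in $\Int\Sigma$. We allow infinite blocks. For generic boundary curves, no orbit segment of a prescribed length meets $\partial\Sigma$ three times. This follows by transversality, once the curves avoid the countably many periodic orbits.

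\begin{Lemma}\label{sections}
Let $d$ be as above, or let $d(s,t)=|s-t|$, and let $R\ge2$. Let $Z$ be a compact nonsingular set, each point of which has $d(0,t)\ge40R$ for some $t\in[0,T]$. Let $\mathcal G$ be a compact set of orbit segments, none of which passes twice through a point of $Z$ when prolonged by $T+2$ at both ends. Then there is a finite union $\Sigma$ of arbitrarily small discs, nearly orthogonal to the flow, such that:
\begin{itemize}
\item[(a)] every point of $Z$ meets $\Int\Sigma$ at a time $|t|<T+2$;
\item[(b)] every block in $\mathcal G$ has $d>R$ between its ends.
\end{itemize}
\end{Lemma}

\begin{proof}
Cover $Z$ by short flow boxes over discs $D_1,\dots,D_n$, so small that no prolonged segment meets the same $D_i$ twice. At stage $i$, consider the compact set of points of $Z$ in the $i$th box for which (a) still fails. Cover its projection to $D_i$ by tiny discs, each meeting at most eight others. We move these one at a time along the flow, to the normal disc at a time $t\in[0,T]$ from a point of that set.

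The old boundaries may be taken generic. So a block in $\mathcal G$ joining the new disc to an old one ends near one of at most twelve times on the reference orbit. These are two near-boundary passages, the nearest interior passage on each side, and the positions of the eight neighbours. The values $d(0,t)$ fill $[0,40R]$. Keeping $t$ at $d$-distance more than $R+1$ from one given time excludes an interval of values of length at most $2R+2$. Hence a suitable $t$ exists, and (b) holds if the disc is small enough.
\end{proof}

\begin{Lemma}\label{distortion}
Let $L>0$. After one step, every orbit in $K$ has $d(s,t)>L$ for some $s,t$.
\end{Lemma}

\begin{proof}
Fix $p_0$ and a large $T_1$. Excise the sinks and sources of period at most $100T_1$, and let $V$ be a small isolating neighbourhood of the saddles of such periods. On these saddles $d$ is unbounded. Apply Lemma \ref{sections} to $Z=K\setminus V$, with time as the pseudometric and $R=T_1+1$. We get thin disjoint flow tubes of length $T_1$, and every other orbit in $K$ crosses the interior of one of them. If $d>L+1$ somewhere along the central orbit of a tube, we leave that tube alone.

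Otherwise put $f(t)=\frac12\log|\det\psi_t|$ along the central orbit, and let $t_0$ maximise $f$. Reversing time if necessary, assume $T_1-t_0\ge T_1/2$. Put $G(t)=\int_{t_0}^te^{-f}$. On $[t_0+1,T_1]$ the function $G'/G$ is bounded and has integral at least $\log(T_1/C)$.

Take orthonormal coordinates $(x,y)$ on the normal disc at time $t_0$. Transport them by the holonomy of $X_p$ to the other normal discs of the central orbit. For $p$ near $p_0$ they have distortion at most $e^{L+2}$. By variation of constants they move with $p$ at speed at most $Ce^LG/G'$. If $T_1$ is large, there are smooth functions $0\le\alpha_1,\alpha_2\le\eta e^{-3L}G'/G$, supported in disjoint subintervals, with integrals at least $e^{2L+5}$. Add the field
\[
\delta\,\chi(x,y)\bigl(\alpha_1(t)\sin(y/\delta)+\alpha_2(t)\cos(y/\delta)\bigr)\,\partial_x ,
\]
where the cutoff $\chi$ equals $1$ on a core large enough to catch the same orbits. For small $\delta$ its Lipschitz norm, including the $p$-derivative, is at most $C\eta$. Its uniform norm is $O(\delta)$. An orbit in the core keeps its value of $y$, and over one of the two subintervals it undergoes a shear of size at least $e^{2L+4}$. Hence $d>L$ there. Upper semicontinuity of $K$ finishes the proof.
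\end{proof}

The conclusion is open, so we may again assume that almost every parameter has only hyperbolic periodic orbits.

\begin{Proposition}\label{model}
After further steps we have a hyperbolic model with the following property. There is a neighbourhood $O$ of $S$ such that each bi-infinite word meeting $O$ leaves some junction disc with angle at most $C\eta$ between $E^s$ and $E^u$.
\end{Proposition}

\begin{proof}
Angles are measured by their sines. Let $\theta'=c\eta$, where $c$ is a universal constant fixed below, and let $\theta=(\theta'/100)^7$. Take $R$ very large in terms of $\theta$, and apply Lemma \ref{distortion} with $L=80R$. Fix $p_0$. By compactness there is $T$ such that each point of $K$ has $d(0,t)\ge40R$ for some $t\in[0,T]$.

\emph{Blocks.} Excise the sinks and sources of period at most $10T$. Let $V_0$ be a small isolating neighbourhood of the saddles of such periods. Let $V$ be a smaller one whose points stay in $V_0$ for $|t|\le3T$. Apply Lemma \ref{sections} to $Z=K\setminus V$. Take for $\mathcal G$ the segments near $D$ of length at most $3T$ and the segments in $\overline{V_0}$ of length at most $H$, where $H$ is large. Call the result $\Sigma^-$.

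A block in $K$ longer than $3T$ lies in $V_0$, where $\psi$ is dominated. So all blocks in $K$ have $d>R$. This remains true if their ends may lie in slightly larger discs $\Sigma^+$. These are the junction discs. Their boxes of length one are disjoint because $R$ is large.

A block has a most contracted line $s$ at its start and a most expanded line $u$ at its end. For blocks longer than $H$ we compute these from the first and last $H$ units of time, with error less than $\theta/100$. Consecutive blocks \emph{meet at the angle} between the first $u$ and the second $s$. A \emph{stretch} is a concatenation of blocks that meet at angles at least $\theta$.

Each block maps the complement of the $\theta/10$-cone about $s$ into the $\theta/10$-cone about $u$. Therefore stretches are uniformly dominated and have $d\ge R/2$. Their own lines are within $\theta/4$ of those of their first and last blocks. A vector entering at angle $\alpha\ge\theta$ from $s$ is multiplied by at least $\alpha/2$ times the norm of the stretch.

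\emph{Dominated orbits.} Let $\Lambda$ be the compact set of orbits in $K$ that can be cut at points of $\Sigma^+$ so as to form one stretch. Apply (I) to its nonwandering points outside the basins of all sinks and sources. Sinks and sources cannot accumulate on a saddle-type hyperbolic set or on an irrational normally hyperbolic torus. So $\Lambda$ contains finitely many of them, and we excise them.

Each irrational torus is attracting or repelling. Its tangential exponent vanishes, so for $p$ near $p_0$ it persists as a $C^4$ family of tori. Take a transverse circle in it. Compose the return map with an arbitrarily small homeomorphism whose derivative has one jump, and then with the rotation by $\tau$, extending both to an annulus. By (II) and Sard's theorem, for each $p$ and almost every $\tau$ there are periodic orbits, and all of them are hyperbolic and miss the jump. By Fubini's theorem some small $\tau$ works for almost every $p$. We excise these tori too.

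Every ergodic measure on what remains of $\Lambda$ is of saddle type. By domination, $\Lambda$ is hyperbolic. The union of the unstable manifolds contained in $\Lambda$ is a hyperbolic attracting set. We excise it, and likewise its counterpart for stable manifolds. Now $\Lambda\cap\Sigma^+$ is totally disconnected. Indeed, the iterates of a nontrivial continuum would accumulate on a whole unstable or stable manifold.

We may thus choose discs $\Sigma$ between $\Sigma^-$ and $\Sigma^+$ with $\partial\Sigma\cap\Lambda=\emptyset$. By compactness there is $T'$ with the following property. However an orbit of $K$ is cut into blocks, within time $T'$ of each passage near $\partial\Sigma$ two blocks meet at an angle less than $\theta$. We take $\partial\Sigma$ generic, so that no segment of length $4(T'+H)$ passes near it three times.

\emph{Kicks.} Take a fine square grid in the discs, and consider the squares $B$ that meet $K\cap\Sigma$. Allow blocks to end in the doubled squares $2B$ as well. For each $B$ we can list at most three lines $u$ and three lines $s$ that approximate, within $\theta/100$, the lines of all blocks ending or starting in $2B$. One pair suffices unless those blocks have an end near $\partial\Sigma$ within time $H$. Call $B$ \emph{critical} if some listed pair makes an angle at most $2\theta$.

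Treat the critical squares in turn. Choose a unit vector $e_B$ at angle at least $1/100$ from the listed lines and from the vectors of earlier overlapping squares. Put $N_B=a_B\,e_B\otimes e_B^\perp$. Choose $a_B\in[\eta,2\eta]$ so that $(I\pm N_B)Wu$ makes an angle at least $2\theta'$ with $s$. We require this for all listed $u,s$ and all ordered products $W$ of factors $I$ or $I\pm N_{B'}$ from earlier overlapping squares. There are boundedly many conditions, each excluding an interval of length $O(\theta')$. This fixes $c$.

In coordinates with $e_B=\partial_x$, put
\[
h_B(x,y)=\bigl(x+a_B\delta\max\{0,\dist(y/\delta,\mathbb Z)-\chi_B(x,y)\},\,y\bigr).
\]
Here $\chi_B$ is a generic smooth function, negative near $B$ and greater than $1/2$ near $\partial(2B)$ and outside. Let $h$ be the ordered composition of the $h_B$. It is independent of $p$, its Lipschitz distance to the identity is at most $C\eta$, and its uniform distance is $O(\delta)$. The creases from $B$ are nearly parallel to $e_B$.

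\emph{Hyperbolicity.} As $\delta\to0$ and $p\to p_0$, words converge to \emph{limit words}. A limit word is an orbit in $K$ with a factor $I$ or $I\pm N_B$ inserted at each passage through a critical $2B$. The factor is not $I$ on $B$ itself. It suffices to prove that limit words are hyperbolic.

Call a passage \emph{active} if some factor is not $I$. Cut the orbit at all active passages and all passages through $\Sigma$. The pieces between active passages are stretches. At an active passage, the last nontrivial factor puts the incoming direction at angle at least $\theta'$ from the outgoing $s$. So limit words are dominated, and in each $2B$ the incoming $E^u$ and outgoing $E^s$ are close to listed lines. This gives the transversality of the creases. It also gives the last assertion of the proposition, since a critical square either has a single pair or lies within time $H$ of a passage near $\partial\Sigma$.

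Let $g$ be the logarithm of the expansion of $E^u$ over a time interval of length $t$ with $n$ active passages. We claim that
\begin{equation}\label{two}
g\ge\lambda_0t-C_1(n+1),\qquad g\ge\log\|\psi_t\|+n-C_1,
\end{equation}
with $\lambda_0,C_1>0$ independent of the grid. Up to a constant, $e^g$ is at least $(\theta'/4)^n$ times the product of the norms of the stretches. Long stretches accumulate only on $\Lambda$, which gives the first inequality.

For the second, call an active passage \emph{true} if its blocks meet at an angle at most $3\theta$. Write each stretch in singular value form, and split its diagonal factor into two square roots. After normalisation, the matrix between two stretches has norm at most $1$. At a true passage one entry is at most $4\theta$ and the others are at most $e^{-R/4}$, so its norm is at most $5\theta$. Thus $\|\psi_t\|$ is at most the product of the norms of the stretches, times $5\theta$ for each true passage.

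Every other active passage is joined to a passage near $\partial\Sigma$ by a block of length at most $H$. Each passage near $\partial\Sigma$ accounts for at most three of them and lies within time $T'$ of a true passage. Each true passage serves at most two passages near $\partial\Sigma$. Hence at least $n/7-C$ passages are true. Since $(\theta'/4)^7\ge5e^7\theta$, the second inequality follows.

Put $\varepsilon=\lambda_0/(4C_1)$ and $t_1=C_1/\varepsilon$. By Pliss's argument \cite{Pl}, an ergodic measure on $K$ with $\int\log\|\psi_{t_1}\|\le-\varepsilon t_1$ is carried by a sink whose basin contains a ball of fixed radius. We excise these finitely many sinks, and the corresponding sources, before choosing the grid. Consider an ergodic measure on limit words whose active passages have frequency $f$. By \eqref{two}, its exponent along $E^u$ is at least $\max\{\lambda_0-C_1f,\ f-2\varepsilon\}>0$. The same argument applies to $E^s$ in reversed time. Domination and compactness give uniform hyperbolicity.
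\end{proof}

\subsection{Expanding arcs}

Fix a large time $t_*$. A \emph{$u$-arc} is a short arc in a disc with the following two properties. Its past follows a single sequence of branches in the domain for time about $t_*$, and the backward map along this past is $1$-Lipschitz on it. Such an arc is a graph of small slope over $E^u$, so near $K$ it is transverse to the creases. Limits of $u$-arcs are $u$-arcs. Along a single sequence of branches a $u$-arc is expanded, and after time $t_*$ its image consists of $u$-arcs. The same holds for the images of a crease near $K$. We define \emph{$s$-arcs} by reversing time.

Count a vertex as two hits. Say that $(G_m)$ holds if, for segments of length at most $m$ in the domain, there are no periodic orbits through $S$, no triple hits, and only finitely many double hits, transverse when the two passages are distinct.

\begin{Lemma}\label{general}
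For each $m$, an arbitrarily small smooth kick supported near the creases gives $(G_m)$ for almost every $p$.
\end{Lemma}

\begin{proof}
Use a finite-dimensional family of kicks, such as polynomials times a cutoff, that moves any prescribed bounded number of distinct points near $h(S)$ independently. For each sequence of branches, the equations for a periodic point in $S$ of minimal period are submersive. They have two conditions and one unknown. So are the equations for further hits along a non-periodic segment starting in $S$, with one condition for each hit. Apply Sard's theorem for each $p$, and then Fubini's theorem.
\end{proof}

\begin{Lemma}\label{cut}
There is $C_2$, independent of $m$, with the following property. If $(G_m)$ holds, there is $\ell>0$ such that any $u$-arc $\gamma$ of length at most $\ell$ that stays in the domain for time $2m$ is cut into at most $C_2$ pieces up to time $m$. On each piece the distortion is at most $C_2$. Moreover $\gamma$ has a subarc of length at least $|\gamma|/C_2$, each of whose images up to time $m$ is at distance from $S$ at least $1/C_2$ times its own length.
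\end{Lemma}

\begin{proof}
By compactness, if $\ell$ is small the images come near $S$ at no more than two times. At each of these they cross each crease at most once, transversally. Keep the middle third of the longest piece. On a small piece, all tangent vectors are stretched by factors comparable to the norm of one derivative.
\end{proof}

For large $m$, keeping the longest piece at each cut at least doubles the length in time $m$. So every $u$-arc in $K^+$ has an image containing a $u$-arc of length $\ell$. This \emph{growth} uses only hyperbolicity and the absence of triple near-hits.

\begin{Proposition}\label{holes}
After further steps the model is hyperbolic, $K^+$ contains no $u$-arc, and $K^-$ contains no $s$-arc. The same holds for nearby models.
\end{Proposition}

\begin{proof}
Regular periodic orbits move with $p$ at a speed bounded in terms of the hyperbolicity constants. So we can fix $\varepsilon>0$ such that lowering both exponents of such an orbit by $2\varepsilon$, in a tiny moving neighbourhood, costs at most $\eta$ and preserves hyperbolicity. Take $m$ large, and a parameter $p_0$ with $(G_m)$. Say that an arc \emph{leads to} a regular saddle $P$ if a regular image of a subarc crosses $W^s_{\rm loc}(P)$.

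\begin{Claim}\label{saddle}
Each $u$-arc in $K^+$ leads to a regular saddle in $K$ whose two exponents have sum less than $2\varepsilon$.
\end{Claim}

We may assume that the arc has length $\ell$. Apply Lemma \ref{cut} and divide the image of the selected subarc into arcs of length $\ell$. Keep every other one, omitting the two extreme ones, and repeat. After $n$ rounds the arcs kept pull back to a set of length at least $C_3^{-n}\ell$, where $C_3$ is independent of $m$. Their orbits are separated and stay a fixed distance from $S$.

They therefore accumulate on a compact hyperbolic set near which the flow is smooth. On this set, minus the logarithm of the unstable derivative has pressure at least $-O(1/m)>-\varepsilon$. The variational principle gives an ergodic measure with entropy $h>\chi^+-\varepsilon$. Ruelle's inequality for the reversed flow gives $h\le-\chi^-$. Thus $\chi^++\chi^-<\varepsilon$. Anosov's closing lemma gives a saddle near the support with nearly the same exponents. Its local stable manifold is crossed by an image of the original arc, so it lies in $K$. This proves Claim \ref{saddle}.

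By compactness, finitely many saddles serve for all $u$-arcs of length $\ell$ in $K^+$. By the inclination lemma, their unstable manifolds lie in $K^+$, and the relation ``$W^u_{\rm loc}(P)$ leads to $P'$'' is transitive. Keep only the saddles in terminal classes of this relation. Every $u$-arc in $K^+$ still leads to one of them, and every arc of $W^u(P)$ with regular past leads back to $P$.

If $W^u(P)$ misses $O$, its closure is a hyperbolic attracting set near which the flow is smooth, and we excise it. Otherwise $P$ has a regular transverse homoclinic orbit $\Gamma$ through $O$. This orbit contains a point $z$ on a junction disc where the angle is at most $C\eta$.

Make a second list of saddles for $s$-arcs. We may take the lists disjoint, replacing a saddle by a homoclinically related one with nearly the same exponents. Everything below is done for both lists at once, with time reversed for the second.

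By one step, with kicks in tiny neighbourhoods of the saddles, we make the return map of each $P$ linear on a disc $N_P$:
\[
(\xi,\zeta)\mapsto(a\xi,b\zeta),\qquad |a|>1>|ab|.
\]
The orbit $\Gamma$ persists, and we have:

\smallskip
(L) \emph{Every $u$-arc in $K^+$ has an image that crosses the local stable manifold of a listed saddle.}
\smallskip

Indeed, growth persists. For arcs of length $\ell$, leaving $Y$ or crossing is a finite-time condition, stable under uniformly small changes.

We shall twice modify the model in small \emph{zones} around points of finitely many regular transverse homoclinic orbits of $P$. The kicks have bounded derivatives and boundedly many new creases. Shrink $N_P$ so that these orbits meet it only in their two tails. Then take $\ell$ smaller than a fundamental domain in $N_P$.

A \emph{loop} is a passage along one of these orbits that meets a zone. It is preceded and followed by a long stay in $N_P$. After a stay, a vector that entered with bounded slope $|d\zeta/d\xi|$ has slope at most $C|\zeta|$. Suppose that a loop takes such a unit vector to one with $d\xi=q$, at a point with coordinate $\xi$. The next stay then multiplies it by a factor comparable to the \emph{gain} $\mathsf G=|q/\xi|$, and leaves it with slope at most $C|\zeta|/\mathsf G$. Call the modification \emph{tame} if, for the orbits remaining in the domain:
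\begin{itemize}
\item the new creases are transverse to the expanded and contracted directions, and $q$ is bounded away from zero for fixed zones;
\item $\mathsf G$ is bounded below independently of the zones;
\item of any two consecutive loops, one has gain tending uniformly to infinity as the zones shrink.
\end{itemize}

\begin{Claim}\label{tame}
Suppose that the model satisfies {\rm(L)} and $(G_m)$ with $m$ large. A tame modification in small enough zones is hyperbolic and satisfies {\rm(L)}, as do all models near it.
\end{Claim}

Consider an \emph{excursion}, made of $j$ consecutive loops and the $j+1$ adjoining stays. Its derivative takes vectors of bounded slope to nearly horizontal ones. It multiplies them by at least $A_0^{j+1}$, where $A_0\to\infty$ as the zones shrink. The lower bound for $q$ makes the expansion uniformly exponential in time. The determinant is at most $1$ in absolute value, since $|ab|<1$. So the inverse takes vectors away from the horizontal to nearly vertical ones, and stretches them comparably.

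Thus, for either list, an excursion acts like a long stay near $P$. Between excursions the words are those of the old model, whose bounded losses are absorbed by $A_0$. We get an invariant line field that is uniformly expanded, with uniformly contracted quotient. At the old creases the splitting is close to the old one. So the new model is hyperbolic.

Now follow a $u$-arc. Outside excursions use the growth of the old model. If the arc meets a zone and is much longer than it, keep a third that misses the zone. This loss is harmless, since such encounters are far apart in time. Otherwise keep the longest piece between the new creases, and follow it to the end of the next stay.

If the number of turns in that stay varies by more than two along the piece, an image contains a nearly horizontal arc longer than $\ell$. If not, we continue, having lost only a bounded factor for the loop. The factor $A_0^{j+1}$ outweighs these losses. Hence the arc produces a $u$-arc of the old model of length $\ell$, and (L) follows from its uniform stability. With the zones fixed, all these estimates survive $C^1$ small changes. This proves Claim \ref{tame}.

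At a point of a homoclinic orbit, just after a kick, let $y$ be the coordinate $\zeta$ transported forward. Let $\Xi$ be the coordinate $\xi$ transported backward. Scale them so that, at the point, $d\Xi=dy+c\,dx$ with $dx,dy$ orthonormal. So $W^u(P)=\{y=0\}$, $W^s(P)=\{\Xi=0\}$, and $c\neq0$ measures their angle. Put
\[
U=|\partial_py|,\qquad V=\partial_p(\Xi-y).
\]
The homoclinic point slides along $W^u(P)$ with speed about $|V/c|$. So a kick of slope $c$ that follows it costs about $|c|U+|V|$. At $z$ this need not be small.

\begin{Claim}\label{slow}
After one step, Claim \ref{tame} applies and each $P$ has a regular transverse homoclinic orbit with a point on a junction disc where $|c|(1+U)+|V|\le C\eta$.
\end{Claim}

Let $c,U_0,V_0$ be the data at $z$. For large $n$ there is a homoclinic orbit that follows $\Gamma$ twice, with $n$ turns near $P$ in between. Let $z_1,z_2$ be its passages near $z$. In fixed orthonormal coordinates centred at $z_i$, with axes parallel to those at $z$, add the shear $(x,y)\mapsto(x,y+\kappa_ix)$. Put $c_i=\partial_x\Xi(z_i)+\kappa_i\partial_y\Xi(z_i)$, where $\Xi$ is the function defined along $\Gamma$.

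Write $\Delta p$ for the change of parameter. To first order, the point of $W^u(P)$ with abscissa $x$ at $z_1$ reaches $z_2$ with abscissa $x_2$, and leaves with coordinate $\Xi$, where
\begin{align*}
x_2&=c_0a^n\bigl((c_1+o(1))x+(V_0+o(1))\Delta p\bigr),\\
\Xi&=c_2x_2+o(1)x+(V_0+o(1))\Delta p .
\end{align*}
Here $c_0\ne0$ is a constant and $o(1)$ refers to $n\to\infty$. We used that $z_1$ and $z_2$ are within $O(|a|^{-n})$ and $O(|b|^n)$ of $z$, and that $|ab|<1$.

Fix $c_1\neq0$ with $|c_1|<|c|/2$ and $|c_1|(1+U_0)\le\eta$. Take $c_2=-1/(c_0a^n)$. The two drifts cancel:
\[
\Xi=-(c_1+o(1))x+o(1)\Delta p .
\]
A vertical displacement at $z_1$ enters $\Xi$ with coefficient $-1+o(1)$. So for large $n$, which we now fix, the required bound holds at $z_1$. Also $|\kappa_i|\le C\eta$.

Fixed shears serve only for a short range of parameters, so we use many orbits in turn. Prefix one more copy of $\Gamma$, followed by $n'$ turns near $P$. For large $n'$ this gives infinitely many distinct homoclinic orbits that satisfy the same estimates uniformly.

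Divide a small parameter cube into cubes $J'$ of side $l$, and centre the shears at the positions given by the centre of $J'$. For $p\in J'$ the new homoclinic orbit passes within $B_0l$ of these centres. The integer $B_0$ is independent of $n'$ and $l$. Colour the cubes periodically with $(20B_0)^k$ colours, and assign a different orbit to each colour. The small cube is chosen after these finitely many orbits, so the estimates hold throughout it. For $J'$, use along the orbit of its colour the kicks
\[
y\mapsto y+\kappa_i\operatorname{sgn}(x)\min\{|x|,(w-|x|-y^2/w)_+\},
\]
where $w=(4B_0l-\dist(p,J'))_+$, with no kick when $w=0$.

Kicks of one colour have disjoint supports in $p$. Kicks of different colours have disjoint supports in $M$ when $l$ is small. Their Lipschitz norm, including $p$, is at most $C\eta$, and their uniform norm is $O(l)$. For $p\in J'$ they equal the shears within $B_0l$ of the centres.

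Their horizontal slopes are $\kappa_i$, $0$ and $-\kappa_i$. In the formulas above, the last two values replace $c_i$ by numbers of modulus at least about $|c|$. So $q$ is bounded away from zero independently of $l$, and all gains tend to infinity as $l\to0$. The creases satisfy $|dx|\le2|dy|$, while both invariant directions are nearly horizontal. Thus the modification is tame. This proves Claim \ref{slow}.

Use Lemma \ref{general} to restore $(G_m)$ for the new model, and pass to smaller cubes.

\begin{Claim}\label{sink}
After one step, Claim \ref{tame} applies and each $W^u(P)$ meets the basin of an excised sink.
\end{Claim}

At the point given by Claim \ref{slow}, use the moving coordinates $y$ and $x=(\Xi-y)/c$. Let $\mu$, of order $|a|^{-n}$, be the value of $\Xi$ that returns to the homoclinic orbit after $n$ turns near $P$. This return sends $(x,y)$ to
\begin{equation}\label{return}
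x'=O\bigl(|a|^n|\Xi-\mu|+|b|^n\bigr),\qquad y'=O(|b|^n),
\end{equation}
with corresponding bounds on derivatives. Choose $w$ small and then $n$ large. Put $v=c_*w|a|^{-n}$, with $c_*$ a small constant.

Let $\vartheta$ be odd, with $\vartheta(x)=x$ for $|x|\le w$. For $|x|>w$ let it be smooth, with $-1\le\vartheta'\le0$, and zero beyond $3w$. Let $\omega(y)$ be smooth, equal to $1$ for $|y|\le v/2$ and to $0$ for $|y|\ge w$. We require $|\omega'|\le2/w$, $|\partial_v\omega|\le C/w$, and $1-\omega\ge|y|/4w$ for $v\le|y|\le w$. Add the kick
\[
y\mapsto y+\mu-c\,\vartheta(x)\omega(y),
\]
cutting off the tiny translation $\mu$ at a fixed distance. By Claim \ref{slow} it costs at most $C\eta$, and its uniform norm tends to zero with $w$. Now
\[
\Xi=y+\mu+c(x-\vartheta\omega),\qquad \partial_x\Xi=c\,q_0,\qquad q_0=1-\vartheta'\omega .
\]

On $T_0=\{|x|\le w+v,\ |y|\le v\}$ we have $|\Xi-\mu|\le2v$. By \eqref{return}, $T_0$ returns into $\{|x|\le w/2,\ |y|\le v/4\}$. There $\Xi=y+\mu$, and the return map is a contraction for the norm $\max\{|x|/w,|y|/v\}$, since $c_*$ is small and $|ab|^n\to0$. So $T_0$ lies in the basin of a hyperbolic sink, and it meets $W^u(P)$. Excise a trapping neighbourhood containing $T_0$.

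It remains to check tameness in the zone $|x|,|y|\le Cw^{1/2}$, outside $T_0$. Incoming slopes are $O(|y|)$, which is negligible compared with $q_0$. So $q$ is comparable to $q_0$, and $q_0\ge v/4w$. There are three cases.
\begin{itemize}
\item If $|x|>w$ or $|y|\ge w$, then $q_0\ge1$ and $|\Xi|\le Cw^{1/2}$. So the gain is at least a constant times $w^{-1/2}$.
\item If $|x|\le w$ and $w^{1/2}|\mu|\le|y|<w$, then $q_0\ge|y|/4w$ and $|\Xi-\mu|\le2|y|$. So the gain is again at least a constant times $w^{-1/2}$.
\item If $|x|\le w$ and $v<|y|<w^{1/2}|\mu|$, the same inequalities bound the gain below by a constant. By \eqref{return} the orbit comes straight back to the zone with $|y'|\le v/4$. So it either enters $T_0$ or falls under the first case.
\end{itemize}
The new creases are $x=\pm w$. They are transverse to the incoming direction, and $d\Xi$ does not vanish on them. This proves Claim \ref{sink}.

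Finally, by (L) a $u$-arc in $K^+$ would have images accumulating on both branches of some $W^u_{\rm loc}(P)$. They would then enter an excised basin, which is absurd. The same argument applies to $s$-arcs and to nearby models.
\end{proof}

\subsection{Removing the creases}

Fix domains with $Y\subset\Int Y_1$ and $Y_1\subset\Int Y'$, such that Proposition \ref{holes} holds on a neighbourhood of $Y'$. A \emph{corner of order $t$} is a hit whose orbit also hit $S$ at time $t$ earlier. Vertices are corners of order zero. Only corners on long words in the domain matter. We may assume $(G_m)$ for one large $m$.

\begin{Lemma}\label{escape}
Let the model depend on a small real parameter $\tau$ through a smooth kick, and let $x(\tau)$ be a smooth curve of hits. Suppose that just after the hit the velocity $\partial_\tau$ is bounded, with unstable component bounded below. Suppose also that the orbit does not return to the support of the kick before a sufficiently large time. Then the set of $\tau$ whose orbit stays in $Y'$ up to time $t$ has measure at most $Ce^{-\nu t}$. The constants $C,\nu>0$ are uniform.
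\end{Lemma}

\begin{proof}
The velocity grows exponentially, while each later kick adds a bounded term. So the image curves are $u$-arcs up to an exponentially small error. Lemma \ref{cut} and the usual $C^2$ bounded distortion estimate apply to them.

At times $nm$, divide the surviving curves at the cuts and subdivide long pieces into pieces of length between $\ell/2$ and $\ell$. Let $M_n$ be their total $\tau$-measure. Let $Z_n$ be the sum over pieces of the $\tau$-measure times $\ell/\text{length}$. Then $M_n\le Z_n$ and $Z_0\le C$. Since $m$ is large, Lemma \ref{cut} gives $Z_{n+1}\le Z_n/4+CM_n$.

If $Z_n>4CM_n$, then $Z_{n+1}\le Z_n/2$. Otherwise half of $M_n$ lies in pieces of length at least $\ell/8C$. By Proposition \ref{holes} and compactness, each such piece loses a definite fraction in bounded time. Together these alternatives give exponential decay of $M_n$.
\end{proof}

\begin{Lemma}\label{corners}
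After further steps, almost every parameter has the following properties. No orbit staying in $Y'$ has two hits. There is $C_4$ such that, for all large $N$, an orbit staying in $Y_1$ for $|t|\le C_4N$ cannot pass within $e^{-C_4N}$ of $S$ both at time $0$ and at another time $|t|\le2N$.
\end{Lemma}

\begin{proof}
Let $t_2$ be large, and assume $(G_{m'})$ with $m'>3t_2$. There are finitely many corners of order at most $t_2$. Put a small translation, with its own parameter, just after each. It does not move the corner. By Lemma \ref{escape} and Fubini's theorem, we can choose these translations so that for almost every $p$ all these corners leave $Y'$.

Pass to a smaller cube. The creases now have a thin collar, near the invariant set, to which long words in $Y'$ return only after time $t_2$. Add a kick $\mathrm{id}+\tau v$ supported in this collar, where $v$ is the unit tangent to $h(S)$ near the invariant set.

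Fix $p$, and divide the range of $\tau$ into intervals of length $e^{-CN}$. Images of creases cross $S$ transversally. So over each interval the corners of order at most $3N$ lie on at most $e^{C'N}$ smooth curves $x(\tau)$. These are obtained from the implicit function theorem, for each sequence of branches and each small starting arc.

These curves are slow. Let $w_0,w_1$ be the velocities at the two hits. Both are tangent to creases, so each is comparable to its stable component and to its unstable component. No kick acts during the time $t_2$ before the second hit. Hyperbolicity gives
\[
|w_1|\le Ce^{-\lambda t_2}(1+|w_0|),\qquad |w_0|\le C(1+e^{-\lambda t_2}|w_1|).
\]
So $w_1$ is small, the velocity after the kick is close to $v$, and Lemma \ref{escape} applies.

For large $C''$, the set of $\tau$ for which some corner of order at most $3N$ survives for time $C''N$ has measure at most $e^{-N}$. By the Borel--Cantelli lemma and Fubini's theorem we can fix a small $\tau$ with the following property. For almost every $p$ and all large $N$, all these corners leave $Y'$ within time $C''N$. This proves the first assertion.

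Given two near-hits as in the second assertion, follow a crease arc of length $e^{-C_4N/2}$ near the earlier one. By transversality an image meets $S$ no later than the second near-hit. This yields a corner of order at most $3N$ within $e^{-C_4N/3}$ of the given orbit. If $C_4$ is large, Lipschitz continuity forces that orbit to leave $Y_1$ within time $C_4N$.
\end{proof}

Fix such a parameter $p_0$. The set $K\cap S$ is compact and contains no vertex. It is totally disconnected, by Proposition \ref{holes}.

\begin{Lemma}\label{gap}
Let $\varepsilon>0$. For small $r$, each crease arc of length $r/3$ near $K\cap S$ contains a point $y$ with the following property. Every pseudo orbit that starts within $r^{1+\varepsilon}$ of $y$, and whose error at time $t$ is at most $r^{1+\varepsilon}e^{\lambda t/2}$, leaves $Y_1$. The same holds backward in time.
\end{Lemma}

\begin{proof}
There are no double hits, so the proof of Lemma \ref{cut} applies with $m$ as large as we wish. Select subarcs repeatedly until the length reaches $\ell$, or until the arc is about to leave $Y'$. Let $L_t$ be the length of the selected arc at time $t$. Then $L_t\ge cre^{3\lambda t/4}$, and the process takes time $O(\log(1/r))$. For large $m$ the total loss from the selections is at most $r^{-\varepsilon/2}$. Choose $y$ so that its image in the last arc leaves $Y'$ in bounded further time.

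The orbit of $y$ stays at distance at least $cL_t$ from $S$ after the start. An error made at time $s$ is multiplied by at most $Cr^{-\varepsilon/2}L_t/L_s$ by time $t$. Summing the errors, the deviation is at most $Cr^{\varepsilon/2}L_t$. By induction the pseudo orbit therefore follows the same branches, and it leaves $Y_1$ with $y$.
\end{proof}

\begin{Proposition}\label{clean}
After one more step, the model is hyperbolic and $K\cap S=\emptyset$.
\end{Proposition}

\begin{proof}
Write $\Delta p=p-p_0$. Parametrise the creases near $K\cap S$ by $s$, smoothly in $p$ and by arc length at $p_0$. Let $S_N$ be the set of $s$ whose orbit at $p_0$ stays within $e^{-N}$ of $Y$ for $|t|\le C_4N$. Put $r=e^{-C_5N}$, with $C_5$ large.

By Lemma \ref{corners}, within $r^{1/3}$ of $S_N$ and $p_0$ the orbits are regular for $0<|t|\le2N$. Their first and second derivatives are at most $e^{CN}$. The images of the creases at different times $|t|\le N$ are more than $r^{1/2}$ apart.

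\emph{Labels.} Define a covector $V^+(s)$ as follows. The $p$-derivative of the orbit of $s+V^+(s)\Delta p$ is to be orthogonal, at time $N$, to the image of the crease. By hyperbolicity, $V^+$ and this derivative at all times $0\le t\le N$ are bounded independently of $N$. The Lipschitz constant of $V^+$ is at most $e^{CN}$. As $N\to\infty$, $V^+$ converges uniformly to a continuous function on $K\cap S$, and $S_N$ accumulates only on that set.

We give the point $s^++V^+(s^+)\Delta p$ the \emph{forward label} $s^+$. At time $N$ its orbit is within $O(|\Delta p|)$ of the $p_0$-orbit of $s^+$. Define $V^-$ and the \emph{backward label} $s^-$ in the same way.

Fix $\sigma>0$, so small that kicks of size $C\sigma$ preserve hyperbolicity and cost much less than $\eta\beta$. Cover $K\cap S$ by disjoint open arcs $S_1,\dots,S_{n_1}$, such that on $S_i\cap K$ the limit of $V^+-V^-$ is within $\sigma$ of a constant covector $V_i\ne0$. Fix $L>5n_1/\beta$. We work over a cube $J$ centred at $p_0$, of side $l\le r^{3/4}$ to be chosen.

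\emph{Equalising the speeds.} Just after the hit, slide points along $h(S_i)$ so that near $S_N$ the labels satisfy
\begin{equation}\label{labels}
s^+=s^--V_i\Delta p .
\end{equation}
The displacement is $O(\sigma l)$ and its $p$-derivative is $O(\sigma)$. If we cut it off at distance $r^{1/2}$, its spatial derivative tends to zero with $r$.

\emph{Compressing.} Consider each interval $I=[jr,(j+1)r]$ of forward labels within $r^{2/3}$ of $S_N$. Choose $y_I$ in its middle third by Lemma \ref{gap}. Take a vector field $u$ on $I$ that vanishes near the ends, has $|u'|\le\sigma$, and attracts to $y_I$. We can arrange that in time $O(\varepsilon\sigma^{-1}\log(1/r))$ it carries all points more than $r/L$ from the ends to within $r^{1+\varepsilon}$ of $y_I$.

At that many successive passages of the image of $I$ through $\Int\Delta_0$, add a kick that preserves this image and acts on labels by the time-one map of $u$. These passages take a time $N_0\le C\varepsilon N$. The image arcs have distortion close to $1$. So each kick can be supported in a thin lens around its arc, with $C^1$ size $O(\sigma)$. The lenses are disjoint. Points with fixed labels move with $p$ at bounded speed, so the $p$-derivative is also $O(\sigma)$. The displacements are at most $re^{C_0N_0}$, where $C_0$ depends only on the Lipschitz constant of the model. Do the same backward in time with the backward labels.

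Put $l=re^{2C_0N_0}$. None of the constants in the exponents depends on $\varepsilon$. So we may choose $\varepsilon$ small enough that, for large $N$,
\[
N_0\le N/2,\qquad l\le r^{3/4},\qquad l=o\bigl(r^{1+\varepsilon}e^{\lambda N/2}\bigr).
\]
The whole perturbation has uniform norm $O(\sigma l)$, so it is admissible over $J$.

\emph{The exceptional parameters.} Suppose that for some $p\in J$ an orbit of the new model stays in $Y$ and has a hit. The perturbation and the change of parameter are $O(l)$, and $C_5$ is large. So the hit lies in $S_N\cap S_i$ for some $i$.

Suppose that its forward label is more than $r/L$ from $r\mathbb Z$. The compressing kicks bring the label within $r^{1+\varepsilon}$ of some $y_I$. By Lemma \ref{corners}, the orbit meets no other new kick before time $N$. From then on it continues a pseudo orbit for $p_0$ that starts within $r^{1+\varepsilon}$ of $y_I$, has no error before time $N$, and has errors $O(l)$ afterwards. By Lemma \ref{gap} it leaves $Y_1$, a contradiction.

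The same applies to the backward label. By \eqref{labels}, therefore,
\[
\dist(V_i\Delta p,\,r\mathbb Z)\le2r/L .
\]
Since $V_i\neq0$ and $l/r\to\infty$, this holds on a fraction at most $5/L$ of $J$ when $N$ is large. Summing over $i$, all but a fraction $\beta$ of $J$ has $K\cap S=\emptyset$. The sides $l$ tend to zero as $N\to\infty$, as a step requires.
\end{proof}

\paragraph{\bf Proof of Proposition \ref{main}.}
After Proposition \ref{clean}, the field is smooth near $K$ and $K$ is hyperbolic, for all but a fraction $C\beta$ of $Q$. Every other chain transitive set in $D$ lies in an excised set. So these parameters are good. The total perturbation has Lipschitz norm at most $C\eta$. Choose a compact set of good parameters of nearly the same measure, and mollify. \qed

\paragraph{\bf Proof of Theorem A}
Let $D$ range over finite unions of closed balls from a countable basis, and $Q$ over rational cubes. The families with no zero in $Q\times D$ form an open set. In it, the measure of the good parameters in $Q$ is lower semicontinuous. By Proposition \ref{main}, it equals the measure of $Q$ on a residual subset. So a generic family has almost every $p\in Q$ good for $D$, whenever it has no zero in $Q\times D$. Discard these countably many null sets. If $\Lambda$ is a chain transitive set of $X_p$ without singularities, some such pair has $\Lambda\subset D$ and $p\in Q$. Hence $\Lambda$ is hyperbolic. \qed

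\section{The Proof of Theorem B}

We use the following standard fact.

\begin{Lemma}\label{axiom}
If every chain class is hyperbolic, then Axiom A and the no-cycle condition hold.
\end{Lemma}

\begin{proof}
Chain classes near a hyperbolic class lie in a small neighbourhood of it. They are then hyperbolic and chain equivalent to it, by local product structure. So each class is isolated, there are finitely many, and the chain recurrent set is hyperbolic. This is equivalent to Axiom A with no cycles \cite{FS}.
\end{proof}

\paragraph{\bf Proof of Theorem B}
For nonsingular vector fields, apply Theorem A and Lemma \ref{axiom}. Hyperbolicity of the chain recurrent set is an open condition.

For diffeomorphisms, it suffices to show that the families whose hyperbolic parameters have measure greater than $1-\beta$ are dense, since they form an open set. Approximate a given family by a smooth one. Its members are isotopic, so their suspensions form a smooth nonsingular family on one three-manifold. Apply Proposition \ref{main} with $D$ the whole manifold. The return maps of the perturbed flows form a $C^1$ close family of diffeomorphisms. They have hyperbolic chain recurrent set at every good parameter. \qed

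\section{The Proof of Theorem C}

\begin{Lemma}\label{loops}
For a generic family and almost every $p$, all singularities of $X_p$ are hyperbolic and none has a homoclinic orbit.
\end{Lemma}

\begin{proof}
For each $n$, consider the parameters with a non-hyperbolic singularity, or with a singularity whose local unstable and stable manifolds are joined by an orbit in time at most $n$. Take the local manifolds of a size that varies continuously with the hyperbolicity constants, and exhaust by compact ranges of those constants. We obtain countably many conditions, each closed in the family and the parameter. So the measure of each parameter set is upper semicontinuous in the family. Each condition has codimension at least one, so this measure is zero for a dense set of smooth families. It is therefore zero generically.
\end{proof}

\paragraph{\bf Proof of Theorem C}
Take a family and a parameter satisfying Theorem A and Lemma \ref{loops}. Let $\Lambda$ be a nontrivial chain transitive set. If it contains no singularity, it is hyperbolic and has the shadowing property. Suppose that it contains a singularity $\sigma$. By \cite[Lemma 2.4]{WW}, a nontrivial chain transitive set with the shadowing property that contains a hyperbolic singularity forces a homoclinic orbit of that singularity. Lemma \ref{loops} excludes this, so $\Lambda$ does not have the shadowing property.

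If the chain recurrent set has the shadowing property, so does every chain class. Each class containing a singularity is then that singularity alone. All other classes are hyperbolic by Theorem A. Lemma \ref{axiom} gives Axiom A and the no-cycle condition. Conversely, under these conditions a fine pseudo orbit in the chain recurrent set stays in one basic set, where it is shadowed. \qed

\end{document}
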